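\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Non-uniqueness of Vortex Filament Solutions\\ to the 3d Navier-Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vortex filament is an initial vorticity $\alpha\delta_\Gamma$, where $\Gamma$ is an oriented curve and $\alpha$ is its circulation. If $\Gamma$ is smooth and does not intersect itself, the 3d Navier-Stokes equations are known to have a solution for every $\alpha$, unique among those that resemble the Oseen vortex at small scales. We show that uniqueness can fail when either hypothesis on $\Gamma$ is dropped at a single point. For every $\alpha\neq0$, a straight line or a smooth closed curve can be modified in an arbitrarily small ball so that it generates a continuum of mild solutions. The new curve can be smooth with one multiple point, or embedded and bi-Lipschitz with one singular point. The solutions are smooth for positive times, bounded in the critical Morrey space, and asymptotic to the Oseen vortex at every other point of the curve. In contrast, we prove well-posedness for embedded $C^1$ filaments of any circulation. The proof starts from an unstable self-similar profile found with computer assistance by Cadiot, Ionescu, Jia and Palasek. We transfer its instability to a flow with pure swirl data, and then to filaments by a compactness/rigidity argument.
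\end{abstract}

\tableofcontents

\section{Introduction}

We study the incompressible Navier-Stokes equations in $\R^3$, written for the vorticity $\omega=\nabla\times u$:
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=\Delta\omega,\qquad u=\nabla\times(-\Delta)^{-1}\omega .
\end{equation}
A \emph{vortex filament} is an initial vorticity $\omega_0=\alpha\delta_\Gamma$, where $\alpha\in\R$, $\Gamma$ is an oriented curve, and $\langle\delta_\Gamma,\varphi\rangle=\int_\Gamma\varphi\cdot dx$. Such data have locally infinite energy. They belong to the scale-invariant Morrey space $M^{3/2}$ of measures with finite norm $\sup_{x,r}r^{-1}|\omega|(B_r(x))$, and one solves the equations in the integral form
\begin{equation}\label{mild}
\omega(t)=e^{t\Delta}\omega_0-\int_0^te^{(t-s)\Delta}\nabla\cdot(\omega\otimes u-u\otimes\omega)(s)\,ds .
\end{equation}
When $\Gamma$ is the vertical axis, the heat flow is already a solution. It is the \emph{Oseen vortex}
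\[
\omega=\frac\alpha tG(\xi)e_3,\quad u=\frac{\alpha}{\sqrt t}v^G(\xi),\qquad \xi=\frac{(x_1,x_2)}{\sqrt t},\quad G=\frac{e^{-|\xi|^2/4}}{4\pi},\quad v^G=\frac{\xi^\perp}{2\pi|\xi|^2}\bigl(1-e^{-|\xi|^2/4}\bigr).
\]

In the plane, the corresponding problem is completely understood. Building on work of Gallay and Wayne \cite{GW}, Gallagher and Gallay \cite{GG} proved that every finite measure generates a unique solution, whatever the positions and strengths of its point vortices. In three dimensions, Giga and Miyakawa \cite{GM} proved well-posedness for data that are small in $M^{3/2}$. Large circulations were first reached for circular filaments \cite{FS,GS}; see \cite{GH} for helices and \cite{FIV} for recent work on the motion of the curve. Bedrossian, Germain and Harrop-Griffiths \cite{BGH} treated all circulations and all smooth closed curves without self-intersections. They proved uniqueness among solutions that are close to the Oseen vortex at small scales. Bedrossian and Golding \cite{BG} enlarged this class for the straight filament. They also suggested that well-posedness may be false for filaments that are rough or intersect themselves. To our knowledge no example of either kind was known. Our main result confirms both suggestions, for every nonzero circulation.

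For other critical data, non-uniqueness is now established. Jia and \v Sver\'ak \cite{JS} showed how it can result from an unstable self-similar solution, and Guillod and \v Sver\'ak \cite{GuS} found such solutions numerically, with pure swirl initial data. The mechanism was made rigorous with a force in \cite{ABC}. Without a force it was made rigorous, using computer assistance, by Hou, Wang and Yang \cite{HWY} and by Cadiot, Ionescu, Jia and Palasek \cite{CIJP}. Analytic constructions based on cascades appear in \cite{CP,HQSZ}.

Two obstacles separate these results from filaments. First, the circulation is fixed and may be large, so a filament is not close to any smooth field in a critical norm. Second, near a multiple point a smooth curve looks like a union of straight lines, whose vorticity is radial. The initial vorticity in \cite{CIJP} is azimuthal, and radial fields cannot approximate it even weakly. We overcome the first obstacle by using only weak convergence, together with the rigidity of planar flows. We overcome the second by generating the azimuthal vorticity dynamically, from a rapidly oscillating swirl.

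\section{Main results}

\subsection{Preliminaries}

We use the mild solutions of \cite{BG}, with one additional scale-invariant bound.

\begin{definition}\label{def:reg}
A \emph{mild solution} on $[0,T]$ is a bounded, weak-$*$ continuous map $\omega:[0,T]\to M^{3/2}$ that satisfies \eqref{mild}, with the integral converging absolutely in $M^{3/2}$. It is \emph{regular} if $\sup_{0<t\le T}\sqrt t\,\|u(t)\|_{L^\infty}<\infty$.
\end{definition}

Regular solutions are smooth for $t>0$. We magnify a velocity field around the point $x$, at scale $\rho$, by setting
\[
u^{x,\rho}(y,t)=\rho\,u(x+\rho y,\rho^2t).
\]

\subsection{Statement of Main Results}

\begin{main}\label{thm1}
Let $\alpha\ne0$. Let $\Gamma_0$ be a straight line or a smooth embedded closed curve, and let $\mathcal B$ be a ball centered on $\Gamma_0$. There are a point $x_*\in\mathcal B$ and a curve $\Gamma$, equal to $\Gamma_0$ outside $\mathcal B$, such that $\alpha\delta_\Gamma$ generates a continuum of regular solutions on some interval $[0,T]$. The curve can be chosen of either of the following kinds.
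\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ is a smooth immersed curve. It passes through $x_*$ finitely many times, in pairwise non-parallel directions, and has no other self-intersection.
\item $\Gamma$ is an embedded bi-Lipschitz curve, smooth except at $x_*$.
\end{enumerate}
There is $\nu>0$ such that any two of these solutions satisfy $\sqrt t\,\|u_1(t)-u_2(t)\|_{L^\infty}\lesssim t^\nu$. For each of them and each $x\in\Gamma\setminus\{x_*\}$, the fields $u^{x,\rho}$ converge as $\rho\to0$ to the Oseen vortex of circulation $\alpha$ along the tangent line.

The same conclusions hold, with $x_*=0$, for a suitable finite union $\Gamma$ of oriented straight lines through the origin.
\end{main}

\begin{remark}
The solutions have the same limiting behavior in self-similar variables as $t\to0$, at every point including $x_*$. So no condition on these limits, of the kind imposed in \cite{BGH,BG}, can select one of them.
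\end{remark}

\begin{remark}
The proof uses one computer-assisted result, quoted as Theorem \ref{thm:CIJP}, and no other computation. The number of lines in (a) and the bi-Lipschitz constant in (b) depend on $\alpha$, and we have no useful bound for them.
\end{remark}

The tools needed for Theorem \ref{thm1} also show that (b) is sharp. By a \emph{$C^1$ filament} we mean an embedded $C^1$ curve that is closed, or that coincides with a straight line outside a compact set.

\begin{main}\label{thm2}
Let $\alpha\in\R$.
\begin{enumerate}[label=(\alph*)]
\item Let $\Gamma$ be a $C^1$ filament, and let $\mathbf t$ be a uniformly continuous unit vector field on $\R^3$ that is tangent to $\Gamma$. For some $T>0$, there is exactly one regular solution on $[0,T]$ with datum $\alpha\delta_\Gamma$ such that
\begin{equation}\label{tilt}
\lim_{t\to0}t\,\|\omega(t)\times\mathbf t\|_{L^\infty}=0 .
\end{equation}
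\item There is $\eps(\alpha)>0$ with the following property. If $\Gamma:\R\to\R^3$ is parametrized by arclength and $|s-s'|\le(1+\eps)|\Gamma(s)-\Gamma(s')|$ for all $s,s'$, then $\alpha\delta_\Gamma$ generates a global regular solution. It is unique among solutions that stay close to planar flows in the sense of Lemma \ref{lem:planar}.
\end{enumerate}
\end{main}

\begin{remark}
We do not decide whether the Oseen vortex is the only regular solution for the exactly straight filament, which is the expectation expressed in \cite{BG}. Theorem \ref{thm1} shows that any such uniqueness is destroyed by changing the line in an arbitrarily small ball. The case of only two crossing strands also remains open.
\end{remark}

\subsection{Conventions}

\begin{itemize}
\item We write $a\lesssim b$ if $a\le Cb$. Constants may depend on $\alpha$ and on objects that have already been fixed.
\item $\PP$ is the Leray projection, and $(\nabla\cdot(u\otimes v))_i=\partial_j(u_iv_j)$.
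\item $\theta$ is the azimuth, $\phi$ is the polar angle, and $J$ is the reflection in the plane $x_3=0$. A vector field is \emph{symmetric} if it is axisymmetric and invariant under $J$.
\item Fields in linear problems may be complex. We pass to subsequences without comment.
\end{itemize}

\section{Preliminaries}

\subsection{Analysis in Critical Spaces}

Set
\[
B(u,v)(t)=-\int_0^te^{(t-s)\Delta}\PP\nabla\cdot(u\otimes v)(s)\,ds,\qquad K_uw=B(u,w)+B(w,u).
\]
The kernel of $\nabla^je^{t\Delta}\PP$ is $O((|x|+\sqrt t)^{-3-j})$. Let $\|f\|_{p,k}^p=\sup_{x,r}r^{-k}\int_{B_r(x)}|f|^p$, so that $\|\cdot\|_{1,1}$ is the norm of $M^{3/2}$. For $0<T\le\infty$, with suprema taken over $0<t\le T$, define
\[
\|u\|_{Y_T}=\sup t^{\frac12}\|u(t)\|_{L^\infty},\quad
\|u\|_{X_T}=\|u\|_{Y_T}+\sup t^{\frac14}\|u(t)\|_{2,2},\quad
\|u\|_{X'_T}=\|u\|_{Y_T}+\sup t^{\frac14}\|u(t)\|_{4,1}.
\]
These norms are scale-invariant, and $X_T'\subset X_T\subset Y_T$. Elements of $X_T$ and $X'_T$ are required to be continuous for $t>0$, but not divergence free. We will have uniform bounds only in $X$. The space $X'$ serves to recover the vorticity.

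A \emph{datum} is a vector measure $m$ with $\|m\|_{1,2}<\infty$. It is rescaled by $m^{x,\rho}(A)=\rho^{-2}m(x+\rho A)$. Put $Sm(t)=e^{t\Delta}\PP m$. We use the following facts.
\begin{itemize}
\item $\|Sm\|_{X_\infty}\lesssim\|m\|_{1,2}$, by the kernel bound and the boundedness of $\PP$ on Morrey spaces \cite{Taylor}.
\item $Sm$ depends only on $\nabla\times m$, since a harmonic field with finite Morrey norm vanishes.
\item If $m_n\rightharpoonup m$ with bounded norms, then $Sm_n\to Sm$ locally uniformly.
\item The Biot-Savart velocity of $\omega_0\in M^{3/2}$ is a datum, with norm $\lesssim\|\omega_0\|_{1,1}$.
\item If $\nabla\times m=\omega_0\in M^{3/2}$, then $Sm\in X'_\infty$. Indeed $\|e^{t\Delta}\omega_0\|_{p,1}\lesssim t^{1/p-1}$, and the Biot-Savart law is bounded from $\|\cdot\|_{4/3,1}$ to $\|\cdot\|_{4,1}$ \cite{Adams}.
\end{itemize}
A \emph{solution with datum $m$} is a field $u\in X_T$ such that $u=Sm+B(u,u)$.

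\begin{lemma}\label{lem:bil}
Let $\mathcal X$ be $X_T$ or $X'_T$. The following statements hold, also with the two arguments of $B$ exchanged.
\begin{enumerate}[label=(\roman*)]
\item $\|B(u,w)\|_{\mathcal X}\lesssim\|u\|_{\mathcal X}\|w\|_{Y_T}$.
\item If $\chi(x)$ is bounded and Lipschitz, then $\|\chi B(u,w)-B(u,\chi w)\|_{\mathcal X}\lesssim_\chi T^{1/4}\|u\|_{\mathcal X}\|w\|_{Y_T}$.
\item If $u_n$ is bounded in $X_1$ and $w_n$ in $Y_1$, then $B(u_n,w_n)$ is locally equicontinuous on $\R^3\times(0,1]$. If $u_n\to u$ locally uniformly and $w_n\to w$ weak-$*$, then $B(u_n,w_n)\to B(u,w)$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
The Morrey norm of $(u\otimes w)(s)$ is $O(s^{-3/4})$. Both Morrey norms are translation invariant and satisfy $\int_{B_r}|f|\lesssim r^{5/2}\|f\|$. Hence convolution with $(|x|+\sqrt{t-s})^{-4}$ maps the Morrey space to itself with norm $O((t-s)^{-1/2})$, and to $L^\infty$ with norm $O((t-s)^{-3/4})$. Integrating in $s$ gives (i). In (ii) the kernel gains the factor $|\chi(x)-\chi(y)|\lesssim|x-y|^{1/2}$. For (iii), the same bounds show that the regions $s<\eps$, $s>t-\eps$ and $|y-x|>1/\eps$ contribute uniformly little, and elsewhere the kernel is smooth.
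\end{proof}

In particular, if solutions are bounded in $X_1$ and their data are bounded, then a subsequence converges locally uniformly to a solution. Its datum is the weak limit of the data.

\begin{lemma}\label{lem:vort}
The velocity of a regular solution is a solution in $X_T$. Conversely, if $u\in X'_T$ is a solution with datum $m$ and $\nabla\times m\in M^{3/2}$, then $\nabla\times u$ is a regular solution.
\end{lemma}

\begin{proof}
For a regular solution, $\|u\|_{2,2}^2\le\|u\|_{L^\infty}\|u\|_{1,2}\lesssim t^{-1/2}$. The field $u-Sm-B(u,u)$ has zero curl and divergence, so it vanishes.

For the converse, write $|f|_p=\|f\|_{p,1}$. Parabolic smoothing gives $\|\nabla u\|_{L^\infty}\lesssim t^{-1}$. Restarting the equation at time $t/2$, with the nonlinearity in the form $u\cdot\nabla u$, gives $|\nabla u|_4\lesssim t^{-3/4}$. In the curl of $B(u,u)$, use $|u\otimes u|_2\lesssim s^{-1/2}$ for $s<t/2$ and $|u\cdot\nabla u|_2\lesssim s^{-1}$ for $s>t/2$. This gives $|\omega|_2\lesssim t^{-1/2}$. Therefore $|u\otimes\omega|_{4/3}\lesssim s^{-3/4}$, so \eqref{mild} holds and yields $|\omega|_{4/3}\lesssim t^{-1/4}$. Finally $|u\otimes\omega|_1\lesssim s^{-1/2}$, so the integral in \eqref{mild} converges absolutely in $M^{3/2}$, with a uniform bound.
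\end{proof}

\begin{lemma}\label{lem:decay}
Let $d\in\{2,3\}$, and let $U$ and $w\in Y_1$ depend only on $t$ and $x\in\R^d$. If $|U|\lesssim(|x|+\sqrt t)^{-1}$ and $w=K_Uw$, then $|w|\lesssim t(|x|+\sqrt t)^{-3}$.
\end{lemma}

\begin{proof}
Suppose $|w|\lesssim t^{(k-1)/2}(|x|+\sqrt t)^{-k}$ with $k\in\{0,1,2\}$. This is true for $k=0$. By scaling, it suffices to improve the bound for $t=1$ and $|x|\ge2$. There
\[
|w(x,1)|\lesssim\int_0^1\!\!\int_{\R^d}\frac{s^{(k-1)/2}\,dy\,ds}{(|x-y|+\sqrt{1-s})^{d+1}(|y|+\sqrt s)^{k+1}} .
\]
The region $|y|\ge|x|/2$ contributes $O(|x|^{-k-1})$. The rest contributes $O(|x|^{-2})$, $O(|x|^{-3}\log|x|)$ and $O(|x|^{-3})$ for $k=0,1,2$ respectively. So $k$ can be replaced by $k+1$.
\end{proof}

\subsection{Planar Flows}

\begin{theorem}[From \cite{GMO,GG,GW}]\label{thm:2d}
For every finite measure $\mu$ on $\R^2$, the 2d vorticity equation has a global solution with $\|\omega(t)\|_{L^1}\le\|\mu\|$, $\|\omega(t)\|_{L^\infty}\lesssim\|\mu\|/t$ and $\omega(t)\rightharpoonup\mu$ as $t\to0$. On any interval $(0,T)$, it is the only solution with this initial value that is continuous into $L^1\cap L^\infty$ and bounded in $L^1$.

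In $L^2(G^{-1}d\xi)$, the operator $\mathcal L=\Delta+\frac12\xi\cdot\nabla+1$ is self-adjoint, and $\mathcal L\le-\frac12$ on functions of mean zero. The operator $\Omega\mapsto v^G\cdot\nabla\Omega+(\nabla^\perp\Delta^{-1}\Omega)\cdot\nabla G$ is skew-symmetric.
\end{theorem}

Call a datum $m$ \emph{planar of mass at most $M$} if $\nabla\times m=e\,(\mu\otimes ds)$, where $e$ is a unit vector, $ds$ is length in the direction $e$, and $\mu$ is a measure on $e^\perp$ with $\|\mu\|\le M$. Let $\cP_M$ be the set of the corresponding two-dimensional solutions, regarded as velocity fields on $\R^3$. It is bounded in $X_\infty$ and invariant under rescalings and rigid motions. By the uniqueness in Theorem \ref{thm:2d}, it is compact for locally uniform convergence, and its elements depend continuously on their data.

\begin{proposition}\label{prop:liouville}
If $U\in\cP_M$, $w\in Y_1$ and $w=K_Uw$, then $w=0$.
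\end{proposition}

\begin{proof}
We may take $w$ real and $e=e_3$.

\emph{First suppose that $U$ is an Oseen vortex, of circulation $\alpha'$, and that $\partial_3w=0$.} Lemma \ref{lem:decay} applies with $d=2$. The component $w_3$ solves a transport-diffusion equation, so its $L^1(\R^2)$ norm is non-increasing. This norm is $O(\sqrt t)$, so $w_3=0$. Write $w=t^{-1/2}W(\xi,\tau)$ with $\tau=\log t$, and let $\Omega=\nabla^\perp\cdot W$. Then
\[
\partial_\tau\Omega+\alpha'v^G\cdot\nabla\Omega-\mathcal L\Omega=-\alpha'W\cdot\nabla G .
\]
We have $|W|\lesssim(1+|\xi|)^{-3}$. Interior parabolic estimates in the original variables give the same bound for $\Omega$. The drift $v^G\cdot\nabla$ annihilates radial functions. For $|\xi|\ge6$,
\[
-\mathcal Le^{-|\xi|^2/6}=\Bigl(\frac{|\xi|^2}{18}-\frac13\Bigr)e^{-|\xi|^2/6}\gtrsim|\nabla G|,\qquad
(\partial_\tau-\mathcal L)\frac{e^{-\tau/4}}{|\xi|^3}=\Bigl(\frac14-\frac9{|\xi|^2}\Bigr)\frac{e^{-\tau/4}}{|\xi|^3}\ge0 .
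\]
The comparison principle gives $|\Omega|\le Ce^{-|\xi|^2/6}+Ce^{-(\tau-\tau_0)/4}|\xi|^{-3}$ for $|\xi|\ge6$ and $\tau\ge\tau_0$, with $C$ independent of $\tau_0$. Letting $\tau_0\to-\infty$, we see that $\Omega$ is bounded in $L^2(G^{-1}d\xi)$. It has mean zero, so Theorem \ref{thm:2d} gives $\frac{d}{d\tau}\|\Omega\|^2\le-\|\Omega\|^2$. Boundedness as $\tau\to-\infty$ forces $\Omega=0$, and so $w=0$.

\emph{Now consider the general case.} Convolution in $x_3$ commutes with $K_U$. We may therefore assume that $w$ has compact Fourier support in $x_3$, so that $\|\partial_3w(t)\|_{L^\infty}\lesssim\|w(t)\|_{L^\infty}$. If $w$ vanishes on some interval $(0,T]$, then $w=0$ by Gr\"onwall's inequality. Otherwise let $T_n\to0$, and choose $x_n$ and $t_n\le T_n$ with $\sqrt{t_n}|w(x_n,t_n)|\ge\frac12\|w\|_{Y_{T_n}}$. Set $w_n=w^{x_n,\sqrt{t_n}}/\|w\|_{Y_{T_n}}$.

Magnifications of a fixed finite measure on $\R^2$, at scales tending to zero, can only converge to a multiple of a Dirac mass. Hence $U^{x_n,\sqrt{t_n}}$ converges to an Oseen vortex, possibly zero. By Lemma \ref{lem:bil}(iii), $w_n$ converges to a nonzero solution of the limiting equation. This limit is independent of $x_3$, which contradicts the first case.
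\end{proof}

We measure the distance to planar flows, at all points and scales, by
\[
\delta_T(u)=\sup_{x\in\R^3,\ \rho^2\le T}\ \inf_{U\in\cP_M}\tn{u^{x,\rho}-U},\qquad \tn v=\sup_{y\in\R^3,\ 0<t\le1}te^{-|y|}|v(y,t)| .
\]
On bounded sets of $Y_1$, convergence in $\tn\cdot$ is the same as locally uniform convergence. The functional $\delta_T$ is $1$-Lipschitz on $Y_T$. It is lower semicontinuous under bounded, locally uniform convergence. Below, $R$ always exceeds the $X_\infty$ norms of all elements of $\cP_M$.

\begin{lemma}\label{lem:planar}
There is $C_M$ such that, for every $R$, there is $\eta>0$ with the following properties. Let $0<T\le\infty$, and consider fields with $\|u\|_{X_T}\le R$ and $\delta_T(u)\le\eta$.
\begin{enumerate}[label=(\roman*)]
\item Each such field satisfies $\|w\|_{Y_T}\le C_M\|w-K_uw\|_{Y_T}$ for all $w\in Y_T$.
\item Two such solutions with the same datum coincide. In particular, such a solution belongs to $\cP_M$ if its datum is planar of mass at most $M$.
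\end{enumerate}
\end{lemma}

It is important that $C_M$ does not depend on $R$.

\begin{proof}
Suppose that $\|u_n\|_{X_{T_n}}\le R$, $\delta_{T_n}(u_n)\to0$, $\|w_n\|_{Y_{T_n}}=1$ and $\limsup\|w_n-K_{u_n}w_n\|_{Y_{T_n}}\le\kappa\le\frac14$. Choose $(x_n,t_n)$ with $\sqrt{t_n}|K_{u_n}w_n(x_n,t_n)|\ge\frac12$, and magnify around $x_n$ at scale $\sqrt{t_n}$. By Lemma \ref{lem:bil}(iii), we obtain in the limit $U\in\cP_M$ and $w\in Y_1$ with $|K_Uw(0,1)|\ge\frac12$. Thus
\begin{equation}\label{limit}
\|w-K_Uw\|_{Y_1}\le\kappa,\qquad\|w\|_{Y_1}\ge\tfrac14 .
\end{equation}
First apply this with $u_n\in\cP_M$ and $\kappa=0$. Proposition \ref{prop:liouville} excludes \eqref{limit}. So there is $C_0\ge1$ such that $\|w\|_{Y_1}\le C_0\|w-K_Uw\|_{Y_1}$ for all $U\in\cP_M$. Then \eqref{limit} is also impossible for $\kappa=1/(8C_0)$. This proves (i) with $C_M=8C_0$.

Let $u_n,u_n'$ be pairs of solutions with the same datum, bounded by $R$, with $\delta_{T_n}(u_n)+\delta_{T_n}(u'_n)\to0$. Any common magnification converges to two elements of $\cP_M$ with the same value of $U-B(U,U)$. These have the same datum, so they are equal. Hence $\|u_n-u_n'\|_{Y_{T_n}}\to0$. For large $n$, (i) then applies to the average $v_n=\frac12(u_n+u_n')$. Since $u_n-u_n'=K_{v_n}(u_n-u_n')$, we get $u_n=u_n'$.
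\end{proof}

\subsection{A Continuation Principle}

\begin{lemma}\label{lem:cont}
Given $A$ and $C_*$, there is $R_0$ such that the following holds for all $R\ge R_0$ and $\eta>0$. Let $\cF\subset X_T$ be a closed subspace with $B(\cF,\cF)\subset\cF$, and let $D:\cF\to[0,\infty)$ be continuous. Let $m^\beta=(1-\beta)m^0+\beta m^1$ for $0\le\beta\le1$, where $\|m^j\|_{1,2}\le A$ and $Sm^j\in\cF\cap X'_T$. Let $u^0\in\cF\cap X_T'$ be a solution with datum $m^0$ such that $\|u^0\|_{X_T}\le A$, $D(u^0)=0$, and $I-K_{u^0}$ is invertible on $\cF$. Assume that every $u\in\cF$ with
\begin{equation}\label{boot}
\|u\|_{X_T}\le R,\qquad D(u)\le\eta
\end{equation}
has two properties:
\begin{enumerate}[label=(\roman*)]
\item $\|w\|_{Y_T}\le C_*\|w-K_uw\|_{Y_T}$ for all $w\in\cF$;
\item if $u$ is a solution with some datum $m^\beta$, then $D(u)\le\eta/2$.
\end{enumerate}
Then there is a continuous path of solutions $u^\beta\in\cF\cap X_T'$ with data $m^\beta$, starting at $u^0$. Each satisfies \eqref{boot}, and $I-K_{u^\beta}$ is invertible on $\cF$.
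\end{lemma}

\begin{proof}
The implicit function theorem starts the path. Its derivative in $\beta$ satisfies
\begin{equation}\label{ode}
\dot u=S(m^1-m^0)+K_u\dot u .
\end{equation}
While \eqref{boot} holds, (i) gives $\|\dot u\|_{Y_T}\lesssim C_*A$. Lemma \ref{lem:bil} then gives $\|\dot u\|_{X_T}\lesssim A+C_*A\|u\|_{X_T}$. By Gr\"onwall's inequality, $\|u\|_{X_T}\le R_0/2$ for a suitable $R_0(A,C_*)$. By (ii), $D(u)\le\eta/2$. Moreover, $\|w\|_{X_T}\lesssim(1+C_*R)\|w-K_uw\|_{X_T}$, so the inverse stays bounded. The path therefore reaches $\beta=1$.

Since $K_u\dot u=K_{\dot u}u$, we may read \eqref{ode} as a linear differential equation for $u$, with a coefficient $\dot u$ that is continuous in $Y_T$. It is uniquely solvable in both $X_T$ and $X_T'$. Hence $u^\beta\in X'_T$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $m_n$ be bounded data with $\nabla\times m_n\in M^{3/2}$, and let $0<T_n\le\infty$. Suppose that, whenever $\rho_n^2\le T_n$, all weak limit points of $m_n^{x_n,\rho_n}$ are planar of mass at most $M$. Then, for large $n$, there is a solution $u_n\in X'_{T_n}$ with datum $m_n$. It satisfies the bounds of Lemma \ref{lem:planar} with a fixed $R$, and $I-K_{u_n}$ is invertible on $X_{T_n}$.
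\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:cont} with $\cF=X_{T_n}$, $D=\delta_{T_n}$, $m^0=0$, $u^0=0$ and $C_*=C_M$. Fix $R\ge R_0$, and take $\eta$ from Lemma \ref{lem:planar}. Only (ii) needs checking. Let $u_n$ be solutions with data $\beta_nm_n$ that satisfy \eqref{boot}. Every limit of $u_n^{x_n,\rho_n}$ satisfies the same bounds on $(0,1]$ and has a planar datum. By Lemma \ref{lem:planar}(ii), it lies in $\cP_M$. Thus $\delta_{T_n}(u_n)\to0$.
\end{proof}

\subsection{Linearized Operators for Self-Similar Flows}

A \emph{profile} $U\in L^4(\R^3)$ defines the self-similar field $u=t^{-1/2}U(x/\sqrt t)$. For $W\in L^4$, let $K_U(\mu)W$ be the value at $t=1$ of $K_u\bigl(t^{\mu-1/2}W(x/\sqrt t)\bigr)$. Since $\|u(s)\|_{L^4}=s^{-1/8}\|U\|_{L^4}$, the heat kernel bounds give
\begin{equation}\label{KU}
\|K_U(\mu)\|_{L^4\to L^4}\lesssim\min(\|U\|_{L^4},\|U\|_{L^\infty}),\qquad\operatorname{Re}\mu>-\tfrac14 .
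\end{equation}
The operator $K_U(\mu)$ is analytic in $\mu$ and tends to zero as $\mu\to+\infty$. It is compact, as one sees by approximating $U$ by test functions.

We call $\mu$ an \emph{eigenvalue} if $W=K_U(\mu)W$ has a nonzero solution. By the analytic Fredholm theorem, eigenvalues are isolated and their eigenspaces are finite dimensional. Suppose that $U\in L^4\cap L^\infty$ is the profile of a solution. Then $u\in X'_\infty$, and by parabolic smoothing $U$ and the eigenfunctions are smooth and tend to zero at infinity. Conversely, a bounded solution of $W=K_U(\mu)W$ lies in $L^4$.

\begin{theorem}[From \cite{CIJP}]\label{thm:CIJP}
Let $\sigma=130$ and $r=|x|\sin\phi$. Let $a$ be the divergence-free field, homogeneous of degree $-1$, given by
\[
a=\frac{\sigma}{|x|^4}\bigl(r(r^2-x_3^2)e_r-2x_3^3e_3\bigr),\qquad\nabla\times a=-\frac{6\sigma rx_3}{|x|^4}e_\theta .
\]
There is a symmetric, swirl-free, self-similar solution $u^\flat$ with datum $a$ and $|u^\flat|\lesssim(|x|+\sqrt t)^{-1}$. Its profile $U^\flat$ has the following properties.
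\begin{enumerate}[label=(\roman*)]
\item There is an eigenvalue $\mu_0\in[0.23,0.24]$ with an axisymmetric eigenfunction.
\item There is no symmetric, swirl-free eigenfunction in $H^1$ with eigenvalue $0$.
\end{enumerate}
\end{theorem}

The existence of $u^\flat$ and part (i) are \cite[Proposition 1.2]{CIJP}. The decay is stated there for the stream function and the vorticity, and passes to the velocity by interior elliptic estimates. Part (ii) follows from the bounds in \cite[Section 1.4.2]{CIJP}, which are proved in Section 2 of that paper. There $U^\flat$ is obtained from an approximate profile by a correction of norm at most $10^{-9}$. The linearization at the approximate profile has an inverse of norm at most $164$ on the symmetric swirl-free class, and the bilinear term has norm at most $0.08$. Since $164\cdot2\cdot0.08\cdot10^{-9}<1$, the linearization at $U^\flat$ is invertible too. Their space $Z$ corresponds to $H^1$ velocities, and a zero mode in $Z$ belongs to their domain $Z_0$ by the equation.

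We also need discrete scalings. A map $g=\lambda Q$, with $\lambda>0$ and $Q\in O(3)$, acts by
\[
(gw)(x,t)=\lambda Q^{-1}w(\lambda Qx,\lambda^2t).
\]
This action preserves the norms and commutes with $B$. Fix such a $g$ with $\lambda>1$. Let $E\subset Y_1$ consist of the fields supported in $\lambda^{-2}<t\le1$. Every $w\in Y_1$ has the form $\sum_{j\ge0}g^jh_j$ with $h_j\in E$. If $u\in X_\infty$ is $g$-invariant, then $K_u$ acts by
\[
(h_j)_j\longmapsto\Bigl(\sum_{l\ge0}K^{(l)}h_{j+l}\Bigr)_j,\qquad\|K^{(l)}\|_{E\to E}\lesssim\lambda^{-l/2}\|u\|_{X_\infty}.
\]
The bound follows from the proof of Lemma \ref{lem:bil}. For $|\zeta|\le1$, let $E_\zeta$ be the space of fields with $h_j=\zeta^jh$. It is isometric to $E$, and $K_u$ acts on it as
\[
\widehat K_u(\zeta)=\sum_{l\ge0}\zeta^lK^{(l)}.
\]
This operator is analytic for $|\zeta|<\lambda^{1/2}$. The space $E_1$ consists of the $g$-invariant fields. Finally, for $\nu>0$, let
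\[
\|w\|_{X^\nu_T}=\sup_{0<T'\le T}(T/T')^\nu\|w\|_{X'_{T'}} .
\]

\begin{lemma}\label{lem:floquet}
Let $u\in X_\infty'$ be $g$-invariant.
\begin{enumerate}[label=(\roman*)]
\item If $u$ is self-similar and its profile tends to zero at infinity, then $\widehat K_u(\zeta)$ is compact. Moreover, $I-\widehat K_u(\zeta)$ is invertible for all but finitely many $|\zeta|\le1$.
\item If $I-\widehat K_u(\zeta)$ is invertible on the circle $|\zeta|=\lambda^{-2\nu}$, then $I-K_u$ has a right inverse on $X^\nu_T$ for $T=\lambda^{-2j}$, with norm independent of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $u^{x,1}\to0$ as $|x|\to\infty$. By Lemma \ref{lem:bil}(iii), each $K^{(l)}$ maps the unit ball to an equicontinuous family that decays uniformly at infinity. So it is compact. The operator $I-K^{(0)}$ is invertible, being of Volterra type. The analytic Fredholm theorem applies.

For (ii), put $q=\lambda^{-2\nu}$. Near the circle, the inverse has a Laurent series $\sum_{l\in\mathbb Z}\zeta^lJ_l$ with $\sum q^l\|J_l\|<\infty$. Given $f=\sum_{j\ge0}g^jf_j$, set $f_j=0$ for $j<0$ and $h_j=\sum_lJ_lf_{j+l}$. Then $w=\sum_{j\ge0}g^jh_j$ solves $w-K_uw=f$, and $\sup q^{-j}\|h_j\|\lesssim\sup q^{-j}\|f_j\|$. Applying Lemma \ref{lem:bil}(i) to $w=f+K_uw$ gives $\|w\|_{X_1^\nu}\lesssim\|f\|_{X_1^\nu}$. The other values of $T$ follow by applying $g^j$.
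\end{proof}

\section{Proof of Theorem 1}

\subsection{Proof Sketch}

The argument has five steps.
\begin{itemize}
\item First, we replace $a$ by a rapidly oscillating pure swirl $b$, whose vorticity is radial. The oscillation decays quickly, but its centrifugal force leaves behind exactly the velocity $a$. This use of a high frequency to create a prescribed low frequency is borrowed from Coiculescu and Palasek \cite{CP}.
\item Second, we approximate $b$ weakly by thin ribbons. We use the classical fact that a vortex loop is equivalent to a sheet of dipoles spanning it. The edges of the ribbons form the filament, and their widths compensate for the size of $\alpha$.
\item Third, we construct a scale-invariant solution from this filament. Each of its magnifications is close either to a planar flow or to the solution from the first step. As in \cite{GG,BG}, rigidity of the limits replaces explicit estimates.
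\item Fourth, we show that the instability persists.
\item Fifth, we insert the singular point into $\Gamma_0$ and construct the unstable solutions. The overall scheme of this step is that of Jia and \v Sver\'ak \cite{JS}.
\end{itemize}

\subsection{Step 1: An Unstable Pure Swirl}

For an even integer $N$, let
\[
b=\gamma N\,\frac{\sin\phi\,\cos N\phi}{|x|}\,e_\theta,\qquad\gamma=\sqrt{12\sigma}.
\]
This field is symmetric and divergence free. It is smooth away from the origin, because $\cos N\phi$ is a polynomial in $x_3/|x|$.

\begin{proposition}\label{prop:swirl}
For large $N$ there is a symmetric self-similar solution $\bar u$ with datum $b$ and profile $\bar U\in L^4\cap L^\infty$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item There is no symmetric eigenfunction with eigenvalue $0$.
\item There is an eigenvalue $\mu_1$ with $\operatorname{Re}\mu_1>0$. It has an axisymmetric eigenfunction that is even or odd under $J$.
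\end{enumerate}
\end{proposition}

In particular, the scenario computed in \cite{GuS}, an unstable profile arising from a pure swirl, does occur, although for a different datum.

\begin{proof}
\emph{Nondegeneracy of $U^\flat$.} Let $W=K_{U^\flat}(0)W$ be symmetric. By Lemma \ref{lem:decay} and smoothing, $|W|\lesssim(1+|x|)^{-3}$ and $W\in H^1$. Since $U^\flat$ has no swirl, $K_{U^\flat}(\mu)$ preserves both swirl-free fields and pure swirls. The swirl-free part of $W$ vanishes by Theorem \ref{thm:CIJP}(ii). The function $f=rW_\theta$ solves
\[
\Delta f-\tfrac2r\partial_rf+(\tfrac x2-U^\flat)\cdot\nabla f=0
\]
and vanishes on the axis and at infinity. By the maximum principle, $f=0$. So $I-K_{U^\flat}(0)$ is invertible on symmetric fields.

\emph{The approximate solution.} Let $V(x,t)=e^{-N^2t/|x|^2}b(x)$. This is a self-similar pure swirl whose profile is bounded by $\gamma$. We look for $\bar u=u^\flat+V+w$ with $w$ self-similar. Since $V\cdot\nabla V=-V_\theta^2e_r/r$, the equation for $w$ is
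\begin{equation}\label{weq}
w=\mathcal E+K_{u^\flat+V}w+B(w,w),\qquad\mathcal E=\int_0^te^{(t-s)\Delta}\PP F(s)\,ds-Sa+K_{u^\flat}V,
\end{equation}
where $F=V_\theta^2e_r/r+(\Delta-\partial_t)V$. We claim that $\|\mathcal E(1)\|_{L^4}\to0$ as $N\to\infty$. Direct integration gives
\begin{equation}\label{Vbound}
\|V_\theta(s)/r\|_{L^4}+\||u^\flat(s)||V(s)|\|_{L^4}\lesssim\bigl\|N|x|^{-2}e^{-N^2s/|x|^2}\bigr\|_{L^4}\lesssim N^{-1/4}s^{-5/8}.
\end{equation}
So the last term of $\mathcal E(1)$ is $O(N^{-1/4})$.

Write $V=fre_\theta$ and $\varrho=|x|$. The vector Laplacian acts on $f$ as
\[
\partial_\varrho^2+\frac4\varrho\partial_\varrho+\frac1{\varrho^2}\bigl(\partial_\phi^2+3\cot\phi\,\partial_\phi\bigr),
\]
and $\partial_tf=\varrho^{-2}\partial_\phi^2f$. Therefore
\[
F=\frac{\gamma^2N^2r}{\varrho^4}e^{-2N^2s/\varrho^2}\cos^2(N\phi)\,e_r-\frac{3\gamma N^2}{\varrho^3}e^{-N^2s/\varrho^2}\cos\phi\,\sin(N\phi)\,e_\theta+O\Bigl(\frac N{\varrho^3}e^{-N^2s/2\varrho^2}\Bigr).
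\]
Let $H(s)=\int_s^\infty F$. Then $\|F(s)\|_{L^4}\lesssim N^{-1/4}s^{-9/8}$ and $\|H(s)\|_{L^4}\lesssim N^{-1/4}s^{-1/8}$. Integrating by parts on $(0,\frac12)$, we find that in $L^4$
\begin{align*}
\int_0^1e^{(1-s)\Delta}F\,ds&=e^\Delta H(0)-e^{\Delta/2}H(\tfrac12)-\int_0^{1/2}\!\Delta e^{(1-s)\Delta}H\,ds+\int_{1/2}^1e^{(1-s)\Delta}F\,ds\\
&=e^\Delta H(0)+O(N^{-1/4}).
\end{align*}
Now $|H(0)|\lesssim|x|^{-1}$, and by the Riemann-Lebesgue lemma
\[
H(0)\rightharpoonup\frac{\gamma^2}4\frac{re_r}{|x|^2}=3\sigma\frac{re_r}{|x|^2}.
\]
The curl of this limit is $-6\sigma rx_3|x|^{-4}e_\theta=\nabla\times a$. By dominated convergence, $e^\Delta\PP H(0)\to e^\Delta a$ in $L^4$. This proves the claim.

\emph{The linear operator.} Consider axisymmetric, divergence-free profiles, and let $\operatorname{Re}\mu\ge0$. The operator $K_V(\mu)$ maps swirl-free fields to pure swirls, with norm $O(1)$ by \eqref{KU}. If $w$ is a pure swirl, then $V\cdot\nabla w+w\cdot\nabla V=-2V_\theta w_\theta e_r/r$. By \eqref{Vbound}, its $L^2$ norm at time $s\le1$ is $O(N^{-1/4}s^{-3/4})$. So $K_V(\mu)$ maps pure swirls to swirl-free fields with norm $O(N^{-1/4})$. In the equivalent norm
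\[
\|W\|_\kappa=\|W-W_\theta e_\theta\|_{L^4}+\kappa\|W_\theta\|_{L^4},\qquad 0<\kappa\le1,
\]
we thus have $\|K_V(\mu)\|\lesssim\kappa+\kappa^{-1}N^{-1/4}$.

\emph{Conclusion.} Choose a small closed disc around $\mu_0$ in the right half-plane, with no eigenvalue of $U^\flat$ on its boundary. Let $C_0$ bound the inverse of $I-K_{U^\flat}(\mu)$ on this boundary, and also at $\mu=0$ on symmetric fields. These operators are block diagonal, so $C_0$ does not depend on $\kappa$. Fix $\kappa$ small enough that $\|K_V(\mu)\|\le1/(8C_0)$ for all large $N$.

The contraction mapping theorem now solves \eqref{weq}, with a symmetric profile $W$ that tends to zero in $L^4$. The resulting profile $\bar U\in L^4$ is bounded, by parabolic smoothing. For large $N$ we have $\|K_{\bar U}(\mu)-K_{U^\flat}(\mu)\|\le1/(4C_0)$, which gives (i).

On the boundary of the disc, the inverse of $I-K_{\bar U}(\mu)$ has norm at most $2C_0$. If it existed throughout the disc, the maximum principle would give the same bound at $\mu_0$. But $I-K_{\bar U}(\mu_0)$ maps a unit eigenfunction of $U^\flat$ to a vector of norm at most $1/(4C_0)$. So the disc contains an eigenvalue. Splitting the eigenfunction into even and odd parts gives (ii).
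\end{proof}

From now on $N$, $b$ and $\bar u$ are fixed, and $M=2|\alpha|$.

\subsection{Step 2: Approximation by Ribbons}

Filaments are not axisymmetric, and we know nothing about neutral modes of $\bar u$ outside the symmetric class. We exclude them by a choice of discrete symmetries.

\begin{lemma}\label{lem:group}
For each of the following groups $\cH$, the equation $w=K_{\bar u}w$ has no nonzero $\cH$-invariant solution in $Y_\infty$.
\begin{enumerate}[label=(\alph*)]
\item $\cH$ is generated by all dilations, by $J$, and by the rotation $R_{2\pi/n_0}$ about the vertical axis, for a suitable even $n_0$. In this case we put $g=2\,\mathrm{Id}$.
\item $\cH$ is generated by $g=\lambda R_{\theta_0}J$, for suitable $\lambda>1$ and $\theta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenspace for $\mu=0$ is finite dimensional, so it involves finitely many angular wavenumbers. Take $n_0$ larger than all of their absolute values. An invariant solution in case (a) is then symmetric, and it vanishes by Proposition \ref{prop:swirl}(i).

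For (b), let $\mathcal N$ be the set of triples $(\mu,k,\pm)$, with $\mu\in i\R$, for which there is an eigenfunction with eigenvalue $\mu$, angular wavenumber $k$ and parity $\pm$ under $J$. This set is countable and does not contain $(0,0,+)$. By Lemma \ref{lem:floquet}(i), the $g$-invariant solutions form a finite dimensional space. Dilations, rotations about the axis and $J$ act on it by commuting isometries. If the space is nonzero, it contains a joint eigenvector. Then $\pm\lambda^{2\mu}e^{ik\theta_0}=1$ for some triple in $\mathcal N$. For each triple this excludes only a null set of pairs $(\lambda,\theta_0)$. It excludes none for $(0,0,-)$.
\end{proof}

\begin{proposition}\label{prop:ribbon}
For each group in Lemma \ref{lem:group}, there are $\cH$-invariant data $m_n$ with $\nabla\times m_n=\alpha\delta_{\Gamma_n}$ and the following properties.
\begin{enumerate}[label=(\roman*)]
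\item $\|m_n\|_{1,2}$ is bounded and $m_n\rightharpoonup b$.
\item If $\rho_n/|x_n|\to0$, all weak limit points of $m_n^{x_n,\rho_n}$ are planar of mass at most $2|\alpha|$.
\item In case (a), $\Gamma_n$ is a finite union of distinct oriented lines through the origin. In case (b), it is a bi-Lipschitz image of $\R$ through the origin, smooth elsewhere.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $m_n=\alpha\,\mathbf n\,dA$ on an oriented surface $\Sigma_n$ with unit normal $\mathbf n$. By Stokes' theorem, $\Gamma_n=\partial\Sigma_n$. We arrange that $m_n\rightharpoonup b$ away from the origin, and that the following holds.
\begin{itemize}
\item[$(*)$] In each ball $B_r(x)$ with $r\le|x|/4$, either $\Sigma_n$ has area $O(r^3/|x|)$, or it is a piece of a single strip whose normal and edge directions are constant up to $o(1)$ as $n\to\infty$.
\end{itemize}
Property $(*)$ bounds $r^{-2}|m_n|(B_r(x))$ for these balls. Summing over dyadic shells bounds it for all balls, which gives (i). Under the magnification in (ii), the first alternative contributes nothing. The second produces a flat region bounded by at most two parallel lines. This gives (ii).

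\emph{Case (a).} Write $b=b_0(\phi)e_\theta/|x|$, so that $|b_0|\lesssim\sin\phi$. Let $n$ run through the multiples of $n_0$, and let $\phi_j=(j-\frac12)\pi/n$ for $1\le j\le n$. In each half-plane $\theta=2\pi k/n$, take the infinite sectors
\[
|\phi-\phi_j|<\frac{\ell_j}2,\qquad\ell_j=\frac{2\pi^2}{n^2}\,\frac{|b_0(\phi_j)|\sin\phi_j}{|\alpha|}.
\]
Orient them by $\mathbf n=\pm e_\theta$, with the sign of $b_0(\phi_j)/\alpha$. The measure $m_n$ is $\cH$-invariant. Testing it against a continuous function gives a Riemann sum for $b$, so $m_n\rightharpoonup b$. Since $n$ is even, $m_n$ is odd under $x\mapsto-x$, and its curl is even. The boundary rays therefore pair up into oriented lines.

To check $(*)$, take $|x|=1$ and put $d_j=n^{-1}\sin\phi_j$. On the unit sphere, the discs of radius $cd_j$ around the centers of the sectors are disjoint, for a fixed $c>0$. Also $\ell_j\lesssim d_j^2$. If $B_r(x)$ meets a sector with $d_j\ge Cr$, where $C$ is a large constant, then it meets no other sector. Otherwise the discs of all the sectors that it meets lie in one disc of radius $O(r)$. Their widths then add up to $O(r^2)$, and the area is $O(r^3)$.

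\emph{Case (b).} Let $\eps=1/n$. Let $x_j$ be the centers of those cubes of the grid $\eps\mathbb Z^3$ that lie in the shell $1<|x|<\lambda$. Write $b(x_j)=\alpha b_j\mathbf n_j$ with $b_j\ge0$ and $|\mathbf n_j|=1$. Let $I_j$ be a diameter of $B_{\eps/4}(x_j)$ orthogonal to $\mathbf n_j$. Join these diameters into one smooth embedded arc in the shell, which meets each ball only in $I_j$. Let it run from a point $p$ of the unit sphere to $gp$, and let it be radial near both ends. Its images under the powers of $g$ form a smooth embedded curve $c(s)$ from $0$ to infinity, parametrized by arclength.

Extend the vectors $\mathbf n_j$ to a smooth $g$-equivariant unit normal field $\mathbf n$ along $c$. Fix a smooth function $\psi\ge0$, supported in $(-\frac18,\frac18)$, with $\int\psi=\frac12$. On $I_j$ let $h_0=\eps^2b_j\psi(s'/\eps)$, where $s'$ is the signed distance to $x_j$. Let $h_0=0$ on the rest of the arc, and extend it by $h_0(gx)=\lambda h_0(x)$. Define
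\[
\Sigma_n=\bigl\{c(s)+y\,\mathbf n(s)\times c'(s):\ |y|\le h_0(c(s))+\delta|c(s)|\bigr\},
\]
oriented by the normal close to $\mathbf n$. For small $\eps$, and $\delta>0$ small in terms of $\eps$, this is an embedded $g$-invariant ribbon.

Call the portions over $|s'|\le\eps/8$, and their images, \emph{wide}, and call the rest \emph{thin}. The wide portion on $I_j$ carries the total vector $\eps^3b(x_j)+O(\delta)$. The thin portions in the shell have area $O_\eps(\delta)$. Hence $m_n\rightharpoonup b$ away from the origin if $\delta$ is small enough.

To check $(*)$, take $1\le|x|\le\lambda$ and a small constant $c_0>0$. If $r\ge c_0\eps$, the wide portions contribute $O(r^3)$, since each has area $O(\eps^3)$. If $r<c_0\eps$ and the ball meets a wide portion, it sees only one flat strip, whose edges have slope $O(\eps)$. Since $c$ is smooth and embedded, there is $r_\eps\in(0,c_0\eps)$, independent of small $\delta$, with the following property. A ball of radius at most $r_\eps$ that meets only thin portions sees a single strip, with directions constant up to $O(\eps)$. Finally, choose $\delta$ so small that the thin portions contribute at most $r^3$ whenever $r\ge r_\eps$. This proves $(*)$.

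The two edges of the ribbon, together with the origin, form an embedded curve $\Gamma_n$. Parametrized by arclength from the origin, it satisfies $\Gamma_n(\lambda^2s)=g^2\Gamma_n(s)$. The ratio $|\Gamma_n(s)-\Gamma_n(s')|/|s-s'|$ extends to a positive continuous function on the compact set $1\le\max(|s|,|s'|)\le\lambda^2$. By scaling, $\Gamma_n$ is bi-Lipschitz.
\end{proof}

\subsection{Step 3: An Invariant Filament Solution}

Fix one of the two groups. Proposition \ref{prop:swirl}(ii) gives a nonzero field
\[
w_0=K_{\bar u}w_0\in E_{\zeta_0},\qquad\zeta_0=\pm\lambda^{-2\mu_1},\quad|\zeta_0|<1 .
\]
By Lemma \ref{lem:floquet}(i), we can choose $\nu\in(0,\frac14)$ so that the circle $\mathcal C=\{|\zeta|=\lambda^{-2\nu}\}$ encloses $\zeta_0$ and $I-\widehat K_{\bar u}$ is invertible on $\mathcal C$.

Let $\cF$ be the space of $\cH$-invariant fields in $X_\infty$, and set
\[
D(u)=\tn{u-\bar u}+\delta_\infty(u-\bar u).
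\]
We will use repeatedly that
\begin{equation}\label{far}
\bar u^{x_n,\rho_n}\to0\quad\text{and}\quad b^{x_n,\rho_n}\rightharpoonup0\qquad\text{if }\rho_n/|x_n|\to0 .
\end{equation}
Thus $D(u)$ is small when $u$ is close to $\bar u$ near the origin and close to planar flows far from it.

\begin{lemma}\label{lem:inv}
There is $C_*$ such that, for every $R$, there is $\eta>0$ with the following properties. Let $u\in\cF$ satisfy $\|u\|_{X_\infty}\le R$ and $D(u)\le\eta$.
\begin{enumerate}[label=(\roman*)]
\item $\|w\|_{Y_1}\le C_*\|w-K_uw\|_{Y_1}$ for all $\cH$-invariant $w$, and for all $w\in E_\zeta$ with $\zeta\in\mathcal C$.
\item If $u$ is a solution with datum $b$, then $u=\bar u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u=\bar u$, (i) holds with some constant $C_0$, by Lemmas \ref{lem:floquet}(i) and \ref{lem:group}. Increase $C_0$ so that $C_0\ge C_M$, and let $C_*=8C_0$. Suppose that (i) fails for fields $u_n$ with $D(u_n)\to0$, and for $w_n$ of norm one. Choose $(x_n,t_n)$ with $\lambda^{-2}<t_n\le1$ and $\sqrt{t_n}|K_{u_n}w_n(x_n,t_n)|\ge\frac12$.

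If $x_n$ is bounded, pass to the limit without rescaling. We obtain \eqref{limit} with $U=\bar u$ and $\kappa=1/(8C_0)$, for a field $w$ in one of the classes in (i). If $|x_n|\to\infty$, magnify around $x_n$ at scale $\sqrt{t_n}$. By \eqref{far}, we obtain \eqref{limit} with $U\in\cP_M$. Both cases contradict the choice of $C_0$.

Now let $u_n$ be solutions with datum $b$, bounded by $R$, with $D(u_n)\to0$. They converge to $\bar u$ locally uniformly. If $|x_n|\to\infty$, any limit of $u_n^{x_n,1}$ is a planar flow with zero datum, so it is zero. By invariance, $\|u_n-\bar u\|_{Y_\infty}\to0$. So (i) applies to $\frac12(u_n+\bar u)$ for large $n$, and gives $u_n=\bar u$.
\end{proof}

\begin{proposition}\label{prop:base}
There are $R$ and $\eta$, admissible in Lemmas \ref{lem:planar} and \ref{lem:inv}, with the following property. For large $n$ there is a continuous path of solutions $u_n^\beta\in\cF\cap X'_\infty$, with data $(1-\beta)b+\beta m_n$ and $u_n^0=\bar u$, that satisfy \eqref{boot}. Moreover, $D(u_n^1)\to0$.
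\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:cont} with the constant $C_*$ of Lemma \ref{lem:inv}. Fix $R\ge R_0$, and then $\eta$. The operator $I-K_{\bar u}$ is invertible on $\cF$, by Lemma \ref{lem:group} and the Fredholm alternative. It remains to prove the following claim: if $u_n\in\cF$ are solutions with data $(1-\beta_n)b+\beta_nm_n$ that satisfy \eqref{boot}, then $D(u_n)\to0$.

Any limit of $u_n$ is an invariant solution with datum $b$, and it satisfies \eqref{boot}. By Lemma \ref{lem:inv}(ii), it equals $\bar u$. So $\tn{u_n-\bar u}\to0$.

Next consider $(u_n-\bar u)^{x_n,\rho_n}$. By invariance we may assume that $1\le\rho_n\le\lambda$. If $x_n$ is bounded, the limit is $0\in\cP_M$. If $|x_n|\to\infty$, then by \eqref{far} the limit is also the limit of $u_n^{x_n,\rho_n}$. It is therefore a solution with $X_1$ norm at most $R$ and $\delta_1\le\eta$. Its datum is planar by Proposition \ref{prop:ribbon}(ii). By Lemma \ref{lem:planar}(ii), it lies in $\cP_M$. Hence $\delta_\infty(u_n-\bar u)\to0$.
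\end{proof}

The last argument also applies for fixed $n$, because $\Gamma_n$ is smooth and embedded away from the origin. It gives the following fact.
\begin{itemize}
\item[$(**)$] If $x_k$ stays in a compact subset of $\R^3\setminus\{0\}$ and $\rho_k\to0$, then every limit of $(u_n^1)^{x_k,\rho_k}$ is the planar flow generated by the limit of the data. It is an Oseen vortex or zero.
\end{itemize}

\subsection{Step 4: Persistence of the Instability}

\begin{proposition}\label{prop:unstable}
For large $n$, the solution $u=u_n^1$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $I-K_u$ has right inverses on the spaces $X^\nu_T$, $T=\lambda^{-2j}$, with uniformly bounded norms.
\item There is a nonzero real field $v\in X_1^\nu$ with $v=K_uv$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem:inv}(i) holds along the whole path $u_n^\beta$. By the method of continuity, $I-\widehat K_u(\zeta)$ is invertible on $\mathcal C$, with inverse of norm at most $C_*$. Lemma \ref{lem:floquet}(ii) gives (i).

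Suppose that $I-\widehat K_u(\zeta)$ is also invertible everywhere inside $\mathcal C$. By the maximum principle, the bound $C_*$ holds at $\zeta_0$. Therefore
\[
\|w_0\|_{Y_1}\le C_*\|K_{u-\bar u}w_0\|_{Y_1}.
\]
The right side tends to zero as $n\to\infty$, by Lemma \ref{lem:bil}(iii). Indeed, the norm is a supremum over $\lambda^{-2}<t\le1$. On bounded sets of $x$ we use $u_n^1\to\bar u$, and for $|x|\to\infty$ we use $w_0^{x,1}\to0$. So, for large $n$, invertibility fails somewhere inside $\mathcal C$.

Fix such an $n$, and let $\zeta_*$ be a boundary point of the set where invertibility fails. The norm of the inverse is unbounded near $\zeta_*$. Hence there are $w_k\in E_{\zeta_*}$ of norm one with $w_k-K_uw_k\to0$. Choose $(x_k,t_k)$ with $\lambda^{-2}<t_k\le1$ and $\sqrt{t_k}|K_uw_k(x_k,t_k)|\ge\frac12$.

Suppose that $|x_k|\to\infty$. Magnifying, we obtain a field $U$ with $\|U\|_{X_1}\le R$ and $\delta_1(U)\le\eta$, and a nonzero $w=K_Uw$. This contradicts Lemma \ref{lem:planar}(i). So $x_k$ is bounded, and $w_k$ converges weak-$*$ to a nonzero $w=K_uw\in E_{\zeta_*}$. Since $|\zeta_*|<\lambda^{-2\nu}$, Lemma \ref{lem:bil}(i) gives $w\in X_1^\nu$. Take for $v$ its real or imaginary part.
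\end{proof}

\subsection{Step 5: Closing the Curve}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $n$ as in Proposition \ref{prop:unstable}, and write $m=m_n$ and $u=u_n^1$.

\emph{The curve.} After a translation and a dilation, $\mathcal B\setminus\Gamma_0$ contains as large a ball around the origin as we wish. Cut $\Gamma_n$ down to compact arcs that contain $\Gamma_n\cap\overline{B_{10}}$. Remove a short arc from $\Gamma_0$ inside $\mathcal B$. Join the free ends by disjoint smooth arcs in $\mathcal B\setminus\overline{B_{10}}$, respecting orientations, so as to form a single curve $\Gamma$. It is of kind (a) or (b), with $x_*=0$, and it agrees with $\Gamma_n$ in $B_{10}$.

By changing $\Gamma$ inside $B_1$ we obtain a smooth embedded curve $\Gamma^o$. Let $m'$ and $m^o$ be the velocities of $\alpha\delta_\Gamma$ and $\alpha\delta_{\Gamma^o}$. Proposition \ref{prop:flat}, applied with $T_n\to0$, gives a solution $u^o\in X'_{T_0}$ with datum $m^o$. By Lemma \ref{lem:planar}(ii), it satisfies the analogue of $(**)$ at all points. By Lemmas \ref{lem:planar}(i) and \ref{lem:bil}(i), the inverse of $I-K_{u^o}$ is bounded on $X'_T$, uniformly for $T\le T_0$. It is therefore also uniformly bounded on $X_T^\nu$.

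\emph{The overlap.} Let $d=u-u^o$, so that
\[
d=S(m-m^o)+K_{u^o}d+B(d,d).
\]
Let $\chi_0$ be a smooth cutoff equal to $1$ for $3\le|x|\le8$ and supported in $\mathcal A=\{2\le|x|\le9\}$. The two vorticities agree near $\mathcal A$. Hence $S(m-m^o)$ is bounded on $\mathcal A$, and $(**)$ gives $\|\mathbf 1_{\mathcal A}d\|_{Y_T}\to0$ as $T\to0$. By Lemma \ref{lem:bil}(ii),
\[
(I-K_{u^o})(\chi_0d)=B(\mathbf 1_{\mathcal A}d,\chi_0d)+O(T^{1/4})\qquad\text{in }X'_T .
\]
For small $T$ the quadratic term can be absorbed, and
\begin{equation}\label{overlap}
\|\chi_0d\|_{X'_T}\lesssim T^{1/4}.
\end{equation}

\emph{The glued field.} Let $\chi$ be a smooth cutoff equal to $1$ on $B_5$ and supported in $B_6$. Set $\tilde u=u^o+\chi d$. By Lemma \ref{lem:bil}(ii), the residual $\mathcal E=Sm'+B(\tilde u,\tilde u)-\tilde u$ satisfies
\[
\mathcal E=(1-\chi)S(m'-m^o)+\chi S(m'-m)-B((1-\chi)d,\chi d)+O(T^{1/4})\qquad\text{in }X'_T.
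\]
The first two terms are $O((1+|x|)^{-2})$, because the relevant vorticities agree near the supports of the cutoffs. The third is controlled by \eqref{overlap}. So $\|\mathcal E\|_{X'_T}\lesssim T^{1/4}$ for all small $T$. Since $\nu<\frac14$, also $\|\mathcal E\|_{X^\nu_T}\lesssim T^{1/4}$.

\emph{The linearized operator.} Let $T=\lambda^{-2j}$. Let $\mathcal R_u$ and $\mathcal R_o$ be the right inverses of $I-K_u$ and $I-K_{u^o}$ on $X_T^\nu$. Choose a cutoff $\chi_1$ equal to $1$ on $B_6$ and supported in $B_7$. Choose a cutoff $\chi_2$ equal to $1$ outside $B_5$ and to $0$ on $B_4$. By \eqref{overlap}, $\tilde u-u$ is $O(T^{1/4})$ in $Y_T$ on the support of $\chi_1$. The same is true of $\tilde u-u^o$ on the support of $\chi_2$. Lemma \ref{lem:bil} then gives
\[
(I-K_{\tilde u})\bigl[\chi_1\mathcal R_u(\chi f)+\chi_2\mathcal R_o((1-\chi)f)\bigr]=f+O(T^{1/4}\|f\|_{X_T^\nu})\qquad\text{in }X_T^\nu .
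\]
So, for small $T$, the operator $I-K_{\tilde u}$ has a uniformly bounded right inverse $\mathcal R$ on $X_T^\nu$.

Let $v$ be as in Proposition \ref{prop:unstable}. In the same way, $(I-K_{\tilde u})(\chi\,g^jv)=O(T^{1/4})$. The norm of $\chi\,g^jv$ in $X_T^\nu$ stays bounded below, because $g^j$ moves a point where $v\ne0$ toward the origin. Hence
\[
\tilde v=\chi\,g^jv-\mathcal R(I-K_{\tilde u})(\chi\,g^jv)
\]
is a nonzero element of the kernel of $I-K_{\tilde u}$.

\emph{The solutions.} Fix $T$ small. For every sufficiently small $\eps\in\R$, the equation
\[
w_\eps=\eps\tilde v+\mathcal R\bigl(\mathcal E+B(w_\eps,w_\eps)\bigr)
\]
has a solution in a small ball of $X^\nu_T$, by the contraction mapping theorem. The equation shows that $w_\eps$ determines $\eps$, so these fields are distinct. Each $\tilde u+w_\eps\in X_T'$ is a solution with datum $m'$. By Lemma \ref{lem:vort}, its vorticity is a regular solution with datum $\alpha\delta_\Gamma$.

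Since $\sqrt t\,\|w_\eps(t)\|_{L^\infty}\lesssim t^\nu$, the two asymptotic statements of the theorem follow from $(**)$ for $u$ and $u^o$. For the union of lines $\Gamma_n$ itself, no gluing is needed: take $\tilde u=u$, $\mathcal E=0$ and $\tilde v=v$.
\end{proof}

\section{Proof of Theorem 2}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $M=|\alpha|$.

(a) Let $\rho_n\to0$ and $\mathbf t(x_n)\to e$. The magnifications of $\alpha\delta_\Gamma$ around $x_n$ can only converge to zero, or to $\alpha\delta_L$ for a line $L$ parallel to $e$. Proposition \ref{prop:flat}, applied with $T_n\to0$, and Lemma \ref{lem:vort} give a regular solution $u$. By Lemma \ref{lem:planar}(ii), $u^{x_n,\rho_n}$ converges to the corresponding Oseen vortex or to zero. By parabolic smoothing the vorticities converge too. This proves \eqref{tilt}, and shows that $\delta_T(u)\to0$ as $T\to0$.

Conversely, let $u'$ be a regular solution that satisfies \eqref{tilt}. It lies in $X_T$ by Lemma \ref{lem:vort}. Any limit of $(u')^{x_n,\rho_n}$ has vorticity of the form $\Omega e$. Since vorticity is divergence free, $\Omega$ is constant in the direction $e$. The bound in $M^{3/2}$ shows that $\Omega$ is bounded in $L^1(e^\perp)$. By Theorem \ref{thm:2d}, the limit belongs to $\cP_M$. Hence $\delta_T(u')\to0$ as $T\to0$. Lemma \ref{lem:planar}(ii) gives $u'=u$ for small times. Uniqueness of bounded solutions extends this to the whole interval.

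(b) Otherwise there are curves $\Gamma_n$, with constants $\eps_n\to0$, for which the conclusion fails. The measures $\delta_{\Gamma_n}$ are bounded in $M^{3/2}$, and their magnifications satisfy the same hypothesis as $\Gamma_n$. A sequence of magnified curves either leaves every compact set or, after a shift of parameter, converges locally uniformly to an isometric embedding of $\R$. So the limiting measure is zero or a straight filament. Proposition \ref{prop:flat} applies with $T_n=\infty$. Together with Lemmas \ref{lem:vort} and \ref{lem:planar}(ii), it gives a contradiction.
\end{proof}

\end{document}
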